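\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\PV}{\operatorname{p.v.}\!}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

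\title{The doubly connected Serrin domains of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all doubly connected domains $\Omega\subset S^2$ in which the problem
\[
-\Delta_{S^2}u=1\ \text{ in }\Omega,\qquad u=0,\quad \partial_\eta u=-c\ \text{ on }\partial\Omega
\]
has a solution. No symmetry or smallness is assumed. Up to congruence, these domains are the symmetric bands around the equator and the members of a sequence of explicit curves, one for each integer $j\ge2$. The $j$-th curve is the global continuation of the $j$-th local branch of Fall, Minlend and Weth. It is parametrized bijectively by the constant $c$, whose exact range we find, and it ends in a necklace of $j$ tangent geodesic discs.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper deals with the overdetermined torsion problem
\begin{equation}\label{serrin}
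-\Delta_{S^N}u=1\quad\text{in }\Omega,\qquad u=0,\quad\partial_\eta u=-c\quad\text{on }\partial\Omega
\end{equation}
in the round unit sphere $S^N$, where $\eta$ is the outer unit normal. A domain $\Omega$ of class $C^2$ is a \emph{Serrin domain} if \eqref{serrin} has a solution $u\in C^2(\ov\Omega)$ for some constant $c$. This constant is positive and determined by $\Omega$, and we call it the \emph{Neumann constant}.

Serrin \cite{Se} showed that balls are the only bounded domains of $\R^N$ with this property. In $S^N$, a Serrin domain is a geodesic ball if it lies in a hemisphere (Kumaresan and Prajapat \cite{KP}), or if $N=2$ and it is simply connected (Espinar and Mazet \cite{EM}). In general rigidity fails. For $\phi:S^{N-1}\to(0,\frac\pi2)$ let
\[
D_\phi=\{((\cos\theta)\sigma,\sin\theta):\ \sigma\in S^{N-1},\ |\theta|<\phi(\sigma)\}.
\]
Constant functions $\phi\equiv\lambda$ give Serrin domains. Fall, Minlend and Weth \cite[Theorem 1.1]{FMW} proved that, for all $N\ge2$ and $j\ge2$, a curve of Serrin domains $D_\phi$ with $\phi$ nonconstant and axially symmetric bifurcates from these at a certain value $\lambda=\lambda_j$. Their theorem is local: it produces domains in an unspecified neighborhood of $D_{\lambda_j}$. The later constructions in \cite{BS} (toric boundaries in $S^3$) and \cite{RSW} (a different nonlinearity) are local too. This leaves two questions. Where do the curves go? And are there other Serrin domains of the same topological type?

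We answer both for $N=2$. In this case we regard $\phi$ as a function of the longitude $s\in\R/2\pi\Z$. The band $D_\lambda$ has the solution $u=\log(\cos\theta/\cos\lambda)$, so its Neumann constant is $\tan\lambda$. Solving the equation for the eigenvalues in \cite[Proposition 3.1]{FMW}, one finds that $\lambda_j$ is the unique root in $(0,\frac\pi2)$ of
\begin{equation}\label{lambdaj}
j\,\sin\lambda\,\tanh(j\artanh\sin\lambda)=1 .
\end{equation}
We take \eqref{lambdaj} as the definition of $\lambda_j$. Our main result is the following.

\begin{Theorem}\label{main}
For each $j\ge2$ the interval
\[
I_j=\Bigl(\tan\lambda_j,\ \tan\frac{\pi}{2j}\Bigr)
\]
is nonempty, and there are functions $\phi_{j,c}:\R/2\pi\Z\to(0,\frac\pi2)$, $c\in I_j$, real analytic in $(c,s)$, with the following properties.
\begin{itemize}
\item[(i)] $D_{\phi_{j,c}}$ is a Serrin domain in $S^2$ with Neumann constant $c$. The function $\phi_{j,c}$ is even, $\frac{2\pi}j$-periodic and strictly increasing on $[0,\frac\pi j]$.
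\item[(ii)] Every doubly connected Serrin domain in $S^2$ with Neumann constant $c$ is congruent to exactly one of the domains
\[
D_{\arctan c},\qquad D_{\phi_{j,c}}\quad(j\ge2\text{ such that }c\in I_j).
\]
\item[(iii)] As $c\downarrow\tan\lambda_j$, we have $\phi_{j,c}\to\lambda_j$ in $C^\infty$. As $c\uparrow\tan\frac\pi{2j}$, the closure of $D_{\phi_{j,c}}$ converges in the Hausdorff distance to the union of the $j$ closed geodesic discs of radius $\frac\pi j$ centered on the equator at the longitudes $\frac\pi j,\frac{3\pi}j,\dots,\frac{(2j-1)\pi}j$.
\end{itemize}
\end{Theorem}

The domains are given explicitly by Jacobi elliptic functions, see \eqref{omega}, \eqref{w} and \eqref{height}. By (ii), the $j$-th local branch of \cite{FMW} consists of domains congruent to the $D_{\phi_{j,c}}$. Together with \cite{EM}, the theorem lists all Serrin domains of $S^2$ with at most two boundary components. It also shows which Neumann constants occur.

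\begin{Corollary}\label{cor}
A doubly connected Serrin domain in $S^2$ that has Neumann constant $c$ and is not rotationally symmetric exists if and only if
\[
c\in\bigl(0,\sqrt2-1\bigr)\cup\Bigl(\tfrac12\sqrt{\sqrt3-1},\ \tfrac1{\sqrt3}\Bigr)\cup\Bigl(\tfrac1{\sqrt2},\,1\Bigr).
\]
\end{Corollary}

Our results are two-dimensional. For $N\ge3$ the analogue of (ii) is false, see Remark \ref{higher}, and we do not determine the global behavior of the branches of \cite{FMW} in those dimensions.

As observed in \cite{FMW}, Serrin domains behave like embedded constant mean curvature hypersurfaces in a space of one more dimension. In this analogy, Theorem \ref{main} corresponds to the classification of embedded constant mean curvature tori in $S^3$ by Andrews and Li \cite{AL}, which extends Brendle's solution of the Lawson conjecture \cite{Br}. For the equation $\Delta u+2u=0$, annular solutions in $S^2$ were recently classified by Parise and Zhu \cite{PZ}; there, only the rotational one exists. Our proof uses neither the two-point maximum principle of \cite{AL,Br} nor the method of \cite{PZ}.

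The closest earlier work concerns the plane. Cerezo, Fern\'andez and Mira \cite{CFM} showed that planar rings with locally constant overdetermined data, and periodic Serrin bands, come from algebro-geometric potentials of the mKdV hierarchy. They also constructed global elliptic families that end in chains or necklaces of discs. Hauswirth and Mira \cite{HM} then proved that every planar Serrin band belongs to the elliptic family. Their proof starts from the reflection symmetry given by moving planes and uses an isospectral deformation. In $S^2$ moving planes give no such symmetry for a ring, so it has to be proved in another way.

Several of our tools are known. Conformal coordinates with constant Hopf differential, the link with mKdV, and the foliation of the elliptic solutions by capillary curves (Lemma \ref{foliation}) appear for the plane in \cite{CFM}. The lift to $\C^2$ in Section \ref{sec2} is a form of the representation of flat surfaces in hyperbolic space \cite{GMM}. Boundary matrices for a Lax pair go back to Sklyanin \cite{Sk} and were applied to the elliptic sinh-Gordon equation in \cite{KS}. Polynomial Killing fields come from the theory of constant mean curvature tori \cite{PS}. The new ingredient is Proposition \ref{key}, which gives the reflection symmetry and the reduction to elliptic functions at the same time.

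The paper is organized as follows. In Section \ref{sec2} we transform \eqref{serrin} into a boundary value problem for a harmonic function on a strip. We attach to it a linear system with a parameter $\mu$ and two reflection operators $R_\pm(\mu)$, one for each boundary component. In Section \ref{sec3} we show by the argument principle that $R_+=\pm R_-$ along a sequence of real values of $\mu$ which is nearly as dense as Jensen's formula allows. Problem \eqref{serrin} supplies two more such values, $\mu=\pm i$, and this forces the symmetry and a pendulum equation. Section \ref{sec4} solves the resulting period problem. The proof is completed in Section \ref{sec5}, and the appendix contains a lemma on entire functions.

\section{The transformed problem and its linear system}\label{sec2}

We identify $S^2$ with $\mathbb{CP}^1$. The point $[\xi]$ with $w=\xi_1/\xi_2$ has longitude $\arg w$ and latitude $\theta$, where $\sin\theta=\frac{1-|w|^2}{1+|w|^2}$. Unitary matrices act by rotations. If $\xi$ is a holomorphic function of $z=x+iy$ with values in $\C^2\setminus\{0\}$, then $[\xi]$ induces the metric
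\begin{equation}\label{metric}
g=\frac{4|\det(\xi,\xi')|^2}{|\xi|^4}\,|dz|^2,\qquad\text{and}\qquad\Delta_g\log|\xi|^2=1
\end{equation}
wherever $g$ is nondegenerate. We write $\langle\xi,\zeta\rangle=\xi_1\ov{\zeta_1}+\xi_2\ov{\zeta_2}$ and
\[
\sigma_1=\mat0110,\qquad\sigma_3=\mat100{-1}.
\]
Throughout, $\e$ stands for either sign, and
\[
b=\sqrt{1+c^2},\qquad a=b/c>1 .
\]

Let $\omega=\rho+i\vartheta$ be holomorphic near the strip $\Sigma=\{|y|\le\tau\}$. We shall consider the problem
\begin{equation}\label{sinh}
\rho(x+L,y)=\rho(x,y),\qquad \e\rho_y=a\sinh\rho\quad\text{on }y=\e\tau .
\end{equation}
For $\mu\in\C$, let $\cS_\mu$ be the two-dimensional space of solutions on $\Sigma$ of
\begin{equation}\label{lin}
\psi'=U\psi,\qquad U=U(z,\mu)=\frac12\mat{-\omega'}{\mu}{\mu}{\omega'}.
\end{equation}
We call a $2\times2$ matrix function $\Psi$ \emph{admissible} if its columns lie in $\cS_i$ and
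\begin{equation}\label{gram}
\Psi\Psi^*=c\mat{ae^{-\rho}}{-\e}{-\e}{ae^{\rho}}\qquad\text{on }y=\e\tau,\quad\e=\pm1.
\end{equation}
In that case we put $\xi=e^{\omega/2}(\Psi_{11},\Psi_{12})$. Adding an imaginary constant to $\omega$ changes neither $U$ nor $[\xi]$.

\begin{Lemma}\label{transform}
{\rm(i)} Let $\Omega\subset S^2$ be a doubly connected Serrin domain with Neumann constant $c$. Then there are $\tau,L>0$, a function $\omega$ satisfying \eqref{sinh} and an admissible $\Psi$ such that $[\xi]$ induces a diffeomorphism $\Sigma/L\Z\to\ov\Omega$.

{\rm(ii)} Conversely, if $\Psi$ is admissible, then $[\xi]$ is an immersion of $\Sigma$, and $u=\log(b/|\xi|^2)$ solves \eqref{serrin} on $\Sigma$ for the induced metric.
\end{Lemma}

\begin{proof}
(i) The boundary of $\Omega$ is real analytic by \cite{KN}. Hence there is a conformal diffeomorphism $\Sigma/L\Z\to\ov\Omega$ which extends holomorphically across the boundary. Lift it to a holomorphic map $\xi$ into $\C^2\setminus\{0\}$. By \eqref{metric}, $u+\log|\xi|^2$ is harmonic on $\Sigma$, and it has analytic boundary values. After multiplying $\xi$ by a zero-free holomorphic function we may therefore assume $|\xi|^2=be^{-u}$. Then $\xi(z+L)$ is a constant unimodular multiple of $\xi(z)$. Define $\omega$ and $Q$ by
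\[
\det(\xi,\xi')=\tfrac12e^\omega,\qquad\xi''=\omega'\xi'-Q\xi .
\]
The functions $\rho$ and $Q$ are $L$-periodic, and $Q$ is holomorphic.

On $y=\e\tau$ we have $g=b^{-2}e^{2\rho}|dz|^2$, so $u_x=0$ and $u_y=-\e ce^\rho/b$. Since $\langle\xi',\xi\rangle=-|\xi|^2u_z$ and $|\xi|^2|\xi'|^2=|\langle\xi',\xi\rangle|^2+|\det(\xi,\xi')|^2$, we get
\begin{equation}\label{bdry}
|\xi|^2=b,\qquad\langle\xi',\xi\rangle=-\tfrac i2\e ce^\rho,\qquad|\xi'|^2=\tfrac14be^{2\rho}\qquad\text{on }y=\e\tau.
\end{equation}
Differentiating the second identity in $x$ and using $\omega'=\rho_x-i\rho_y$ gives
\[
\e\rho_y=\tfrac a2\,(e^\rho-4Qe^{-\rho})\qquad\text{on }y=\e\tau .
\]
So $Q$ is real on $\partial\Sigma$, and by periodicity it is a real constant. The total flux of the harmonic function $\rho$ out of $\Sigma/L\Z$ vanishes, hence $Q>0$. After a dilation of $z$ we have $Q=\frac14$, which gives \eqref{sinh}. Let $\Psi$ be the matrix with rows $e^{-\omega/2}\xi$ and $-2ie^{-\omega/2}\xi'$. The equation for $\xi''$ says that its columns lie in $\cS_i$, and \eqref{bdry} is \eqref{gram}.

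(ii) By \eqref{lin}, $\xi'=\frac i2e^{\omega/2}(\Psi_{21},\Psi_{22})$. The determinant of $\Psi$ is constant, and it has modulus one by \eqref{gram}. Thus $|\det(\xi,\xi')|=\frac12e^\rho$, and \eqref{bdry} holds. The claim follows from \eqref{metric} and \eqref{bdry}.
\end{proof}

Assume now that \eqref{sinh} holds. For a matrix function of $\mu$ we write $\wt A(\mu)=\ov{A(\bar\mu)}$. On the line $y=\e\tau$ define
\[
K_\e(x,\mu)=\mat{\mu}{-i\e ae^{-\rho}}{-i\e ae^\rho}{\mu}.
\]
A direct computation gives
\[
UK_\e-K_\e\wt U-\partial_xK_\e=i\mu(\rho_y-\e a\sinh\rho)\,\sigma_3=0,\qquad K_\e\wt K_\e=\mu^2+a^2 .
\]
Hence, for $\psi\in\cS_{\bar\mu}$, the function $K_\e\ov\psi$ on this line is the restriction of a unique element $R_\e(\mu)\psi$ of $\cS_\mu$. The \emph{reflection operators}
\[
R_\e(\mu):\cS_{\bar\mu}\to\cS_\mu
\]
are antilinear, commute with translation by $L$, and satisfy $R_\e(\mu)R_\e(\bar\mu)=\mu^2+a^2$. We compare them on the real axis, where we define matrices $A_\e(x,\mu)$ by
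\[
(R_\e(\mu)\psi)(x)=A_\e(x,\mu)\,\ov{\psi(x)} .
\]

\begin{Lemma}\label{A}
The matrices $A_\e(x,\mu)$ are smooth in $x$ and entire in $\mu$, and $\det A_\e=\mu^2+a^2$. Moreover:
\begin{itemize}
\item[(a)] $\partial_xA_\e=UA_\e-A_\e\wt U$;
\item[(b)] $\sigma_3A_\e(x,\mu)\sigma_3=-A_\e(x,-\mu)$ and $|A_\e(x,\mu)|\le C(1+|\mu|)e^{\tau|\Im\mu|}$;
\item[(c)] $A_\e(x,0)=-i\e a\mat0{e^{-\rho(x,0)}}{e^{\rho(x,0)}}0$;
\item[(d)] if an admissible $\Psi$ exists, then $A_++A_-=0$ at $\mu=\pm i$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $Z_\e(x,\mu)$ be the matrix with $\psi(x+i\e\tau)=Z_\e\psi(x)$ for $\psi\in\cS_\mu$. It is entire in $\mu$ with determinant one, and $A_\e=Z_\e^{-1}K_\e\wt Z_\e$. Part (a) holds because $R_\e\psi\in\cS_\mu$.

We have $\sigma_3U(\mu)\sigma_3=U(-\mu)$ and $\sigma_3K_\e(\mu)\sigma_3=-K_\e(-\mu)$. Also $\psi_y=iU\psi$, and the Hermitian part of $iU$ has norm at most $\frac12|\Im\mu|+C$, so $|Z_\e^{\pm1}|\le Ce^{\tau|\Im\mu|/2}$. This proves (b). For $\mu=0$ we have $Z_\e=\operatorname{diag}(e^{-d/2},e^{d/2})$ with $d=\omega(x+i\e\tau)-\omega(x)$, which gives (c).

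For (d), note that the columns of $\sigma_3\Psi$ are a basis of $\cS_{-i}$. Write the right-hand side of \eqref{gram} as $cG_\e$, and let $J=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. On $y=\e\tau$,
\[
\ov\Psi=cG_\e(\Psi^T)^{-1}=\frac{c}{\det\Psi}\,G_\e J\Psi J^{-1},\qquad K_\e(x,i)\,\sigma_3G_\e J=i\e(1-a^2).
\]
Therefore $R_\e(i)(\sigma_3\Psi)=i\e c(1-a^2)(\det\Psi)^{-1}\Psi J^{-1}$, and so $R_+(i)=-R_-(i)$. The case $\mu=-i$ follows from (b).
\end{proof}

\section{Spectral properties of the reflection operators}\label{sec3}

The next proposition is the core of the paper. It uses only \eqref{sinh}.

\begin{Proposition}\label{key}
There are numbers $0<\mu_1<\mu_2<\dots$ such that
\[
R_+(\mu_n)=(-1)^{n+1}R_-(\mu_n)\qquad\text{and}\qquad\mu_n\le\frac{(n+1)\pi}{2\tau}+o(1)\quad\text{as }n\to\infty .
\]
\end{Proposition}

\begin{proof}
Let $\mu\ge0$. Then $\wh R_\e=(\mu^2+a^2)^{-1/2}R_\e(\mu)$ is an antilinear involution of $\cS_\mu$. Define $\gamma=\gamma(\mu)\in(0,\frac\pi2]$ by $\cot\gamma=\mu/a$.

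\smallskip\noindent\emph{Step 1. If $\psi\ne0$ and $\wh R_\e\psi=\psi$, then}
\begin{equation}\label{sector}
\psi_1\psi_2\ne0\quad\text{and}\quad|\arg(i\e\psi_1\psi_2)|\le\tfrac\pi2-\gamma\qquad\text{on }y=\e\tau .
\end{equation}
Indeed, on this line the vector $\chi=(e^{\rho/2}\psi_1,e^{-\rho/2}\psi_2)^T$ satisfies $\chi=e^{-i\e\gamma\sigma_1}\ov\chi$. Hence $\chi=e^{-i\e\gamma\sigma_1/2}v$ with $v\in\R^2\setminus\{0\}$, and
\[
i\e\psi_1\psi_2=i\e\chi_1\chi_2=\tfrac12|v|^2\sin\gamma+i\e v_1v_2\cos\gamma .
\]
Since $|v_1v_2|\le\frac12|v|^2$, this gives \eqref{sector}.

\smallskip\noindent\emph{Step 2. The monodromy.}
Let $T$ be translation by $L$, acting on $\cS_\mu$. It has determinant one. Its trace is real because it commutes with $\wh R_+$. For $\mu=0$ the solutions $(e^{-\omega/2},0)^T$ and $(0,e^{\omega/2})^T$ are eigenvectors with unimodular eigenvalues, so $|\tr T|\le2$.

On the real axis the functions $v_\pm=e^{-\mu x/2}(\psi_1\pm\psi_2)$ satisfy
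\[
v_+'=-\tfrac12\omega'v_-,\qquad v_-'=-\mu v_--\tfrac12\omega'v_+ .
\]
For fixed initial values they are bounded on $[0,L]$, uniformly in $\mu\ge0$. It follows that $v_-=e^{-\mu x}v_-(0)+O(1/\mu)$, and then that $v_+=v_+(0)+O(1/\mu)$. Thus $\tr T=e^{\mu L/2}(1+O(1/\mu))$ as $\mu\to\infty$.

Let $\mu_*$ be the largest $\mu\ge0$ with $|\tr T|\le2$. For $\mu>\mu_*$ the eigenvalues of $T$ are $e^{\pm\kappa L/2}$, where $\kappa=\kappa(\mu)>0$ is continuous and
\begin{equation}\label{kappa}
\kappa\to0\quad\text{as }\mu\downarrow\mu_*,\qquad\kappa=\mu+o(1)\quad\text{as }\mu\to\infty .
\end{equation}

\smallskip\noindent\emph{Step 3. The angle between the two reflections.}
Let $\mu>\mu_*$, let $\psi$ be an eigenvector of $T$ for $e^{\kappa L/2}$, and put $F=\psi_1\psi_2$. Both involutions preserve the line $\C\psi$, so $\wh R_\e\psi=e^{-i\beta_\e}\psi$ with $\beta_\e\in\R$. Then $e^{-i\beta_\e/2}\psi$ is fixed by $\wh R_\e$. By Step 1, $F$ does not vanish on $y=\e\tau$, and there $\arg F$ stays within $\frac\pi2-\gamma$ of $\beta_\e-\e\frac\pi2$ modulo $2\pi$.

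The holomorphic function $e^{-\kappa z}F$ is $L$-periodic and maps each boundary line into an open half-plane. So its winding number along both boundary circles of $\Sigma/L\Z$ is zero. By the argument principle it has no zeros, and its logarithm is $L$-periodic. By Cauchy's theorem, the mean of this logarithm over a horizontal period does not depend on $y$. Consequently, for a continuous branch of $\arg F$ on $\Sigma$, the mean on $y=\tau$ exceeds the mean on $y=-\tau$ by exactly $2\kappa\tau$. Hence there is a real number $q\equiv\beta_+-\beta_--\pi\pmod{2\pi}$ within $\pi-2\gamma$ of $2\kappa\tau$, that is,
\begin{equation}\label{q}
\wh R_+\psi=-e^{-iq}\wh R_-\psi,\qquad|q-2\kappa\tau|\le\pi-2\gamma<\pi .
\end{equation}
These conditions determine $q$, and they show that $q$ is continuous in $\mu\in(\mu_*,\infty)$.

\smallskip\noindent\emph{Step 4. Conclusion.}
By \eqref{kappa} and \eqref{q}, we have $q<\pi$ for $\mu$ near $\mu_*$, and $q\to\infty$ as $\mu\to\infty$. Let $\mu_n$ be the smallest $\mu>\mu_*$ with $q=n\pi$. The sequence $(\mu_n)$ increases to infinity, and $2\tau\kappa(\mu_n)<(n+1)\pi$. With \eqref{kappa} this gives the bound on $\mu_n$.

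At $\mu=\mu_n$ the linear map $\wh R_-\wh R_+$ has the eigenvalue $(-1)^{n+1}$ on $\psi$. It has determinant one by Lemma \ref{A}. It commutes with $T$, whose eigenvalues are distinct, so it is diagonalizable. Therefore it equals $(-1)^{n+1}$ times the identity.
\end{proof}

\begin{Proposition}\label{rigid}
Suppose that \eqref{sinh} holds and that an admissible $\Psi$ exists. Then $\rho$ is even in $y$. After adding an imaginary constant, $\omega$ is real on the real axis, and either $\omega\equiv0$ or
\begin{equation}\label{pend}
\omega''=-B\sinh\omega\qquad\text{for some constant }B>0 .
\end{equation}
\end{Proposition}

\begin{proof}
By Lemma \ref{A}(b), the diagonal entries of $A_+\pm A_-$ are odd in $\mu$ and the off-diagonal entries are even. Put
\[
\Pi_0(\mu)=\prod_{n\ge1}\Bigl(1-\frac{\mu^2}{\mu_{2n}^2}\Bigr),\qquad\Pi_1(\mu)=\prod_{n\ge1}\Bigl(1-\frac{\mu^2}{\mu_{2n-1}^2}\Bigr).
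\]

The matrix $A_++A_-$ is invertible at $\mu_1$. It vanishes at $\pm\mu_{2n}$, and $\mu_{2n}\le(n+\frac12)\frac\pi\tau+o(1)$. By Lemma \ref{jensen} with $\beta=\frac12$, the quotient $(A_++A_-)/\Pi_0$ is a polynomial in $\mu$ of degree at most three. It vanishes at $\mu=0$ and $\mu=\pm i$ by Lemma \ref{A}(c),(d). Hence
\[
A_++A_-=\mu(\mu^2+1)\,\Pi_0(\mu)\,M(x),
\]
where $M(x)\ne0$ does not depend on $\mu$ and is diagonal by parity. Lemma \ref{A}(a) now reads
\[
M_x=\tfrac\mu2(\sigma_1M-M\sigma_1)+\tfrac12(\ov{\omega'}-\omega')\sigma_3M\qquad\text{for all }\mu .
\]
The coefficient of $\mu$ shows that $M$ is scalar. The remaining terms then show that $\omega'$ is real on the real axis. So $\rho_y(x,0)=0$ and $\rho$ is even in $y$. We normalize $\vartheta(x,0)=0$. Note that now $\wt U=U$ on the real axis.

The matrix $A_+-A_-$ vanishes at $\pm\mu_{2n-1}$, and $\mu_{2n-1}\le n\frac\pi\tau+o(1)$. By Lemma \ref{jensen} with $\beta=0$, the quotient $(A_+-A_-)/(-2ia\Pi_1)$ is a polynomial of degree at most two. By parity and Lemma \ref{A}(c), its trace-free part has the form
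\[
V=\mat{\mu d}{\mu^2p+e^{-\omega}}{\mu^2r+e^{\omega}}{-\mu d}
\]
with functions $d,p,r$ of $x$. Comparing powers of $\mu$ in $V_x=[U,V]$ gives
\[
r=p,\qquad d'=\sinh\omega,\qquad p'=-\omega'p-d,\qquad r'=\omega'r+d .
\]
Thus $p$ is constant, $d=-p\omega'$, and $p\omega''=-\sinh\omega$. If $\omega\not\equiv0$, we multiply by $\omega$ and integrate over a period to see that $p>0$. This gives \eqref{pend} with $B=1/p$.
\end{proof}

\section{The elliptic solutions and the period problem}\label{sec4}

For $0<E_1<E_2$ put
\[
B=\sqrt{E_1E_2},\qquad k=\sqrt{E_1/E_2},\qquad P(t)=(E_1-t^2)(E_2-t^2).
\]
Let $\omega$ solve \eqref{pend} with $\omega(0)=\log k$ and $\omega'(0)=0$. Every nonzero real solution of \eqref{pend}, for any $B>0$, is a translate of one of these. We have
\begin{equation}\label{omega}
\omega'^2=E_1+E_2-2B\cosh\omega,\qquad Be^{-\omega}=E_2\dn^2\bigl(\tfrac12\sqrt{E_2}\,z,\sqrt{1-k^2}\bigr).
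\end{equation}
So $\omega$ is even and has a minimal real period $\ell$. It is holomorphic for $|y|<\tau_\infty:=2\mathbf K(k)/\sqrt{E_2}$, where $\mathbf K$ is the complete elliptic integral of the first kind, and it has singularities on $|y|=\tau_\infty$. On the line $x=0$ we have $\vartheta=0$ and $\rho\le\log k<0$.

\begin{Lemma}\label{foliation}
Let $\alpha(y)=\sqrt{E_1}\,\sn(\sqrt{E_2}\,y,k)$. For $|y|<\tau_\infty$ we have $\alpha'^2=P(\alpha)$ and
\begin{equation}\label{fol}
\rho_y=\alpha\sinh\rho,\qquad\alpha\rho_x=B\sin\vartheta,\qquad\alpha'=B\cos\vartheta-\alpha^2\cosh\rho .
\end{equation}
\end{Lemma}

\begin{proof}
Taking real and imaginary parts in \eqref{pend} and \eqref{omega}, we get
\[
\rho_{yy}=B\sinh\rho\cos\vartheta,\qquad\rho_{xy}=B\cosh\rho\sin\vartheta,\qquad\rho_x\rho_y=B\sinh\rho\sin\vartheta .
\]
By the last two identities, $\rho_y/\sinh\rho$ does not depend on $x$ near $x=0$. Denote it by $\alpha(y)$. Then $\rho_y=\alpha\sinh\rho$ everywhere by analyticity, and the other two formulas in \eqref{fol} follow. On $x=0$, \eqref{omega} reads $2B\cosh\rho=E_1+E_2+\alpha^2\sinh^2\rho$, so $\alpha'^2=(B-\alpha^2\cosh\rho)^2=P(\alpha)$. As $\alpha$ is analytic with $\alpha(0)=0$ and $\alpha'(0)=B$, it is the stated function.
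\end{proof}

Thus the boundary condition in \eqref{sinh} holds exactly when $a=\alpha(\tau)$. Since $a>1$, this requires $E_1>1$, which we assume from now on. Set
\[
\Lambda=\sqrt{P(1)},\qquad U=U(z,i),\qquad W=\mat{-i\omega'}{Be^{-\omega}-1}{Be^\omega-1}{i\omega'} .
\]
By \eqref{pend} and \eqref{omega}, $W'=[U,W]$ and $W^2=\Lambda^2$. So there is a nonzero $\psi^+\in\cS_i$ with $W\psi^+=\Lambda\psi^+$. The function $\psi^-(z)=\sigma_3\ov{\psi^+(\bar z)}$ lies in $\cS_i$ and satisfies $W\psi^-=-\Lambda\psi^-$. Let
\[
\Phi=(\psi^+,\psi^-),\qquad w=\psi_1^+/\psi_1^- .
\]
We choose the phase of $\psi^+$ so that $w(0)=1$. From \eqref{lin} and the first row of $W\psi^\pm=\pm\Lambda\psi^\pm$ we obtain
\begin{equation}\label{w}
\frac{w'}w=\frac{i\Lambda}{Be^{-\omega}-1},\qquad w(\bar z)=\frac1{\ov{w(z)}},\qquad w(-z)=\frac1{w(z)} .
\end{equation}
On the real axis $Be^{-\omega}\ge E_1>1$. Hence $w$ maps the real axis to the equator with strictly increasing longitude, and
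\[
w(z+\ell)=e^{i\Theta}w(z),\qquad\Theta=\Theta(E_1,E_2):=\int_0^\ell\frac{\Lambda\,dx}{Be^{-\omega}-1}.
\]
We also define, for $1<a<\sqrt{E_1}$,
\[
H(a,E_1,E_2)=\PV\int_0^a\frac{\Lambda\,dt}{(t^2-1)\sqrt{P(t)}} .
\]

\begin{Proposition}\label{closing}
Let $1<E_1<E_2$. There is exactly one $\tau\in(0,\tau_\infty)$ such that $a:=\alpha(\tau)>1$ and an admissible $\Psi$ exists for $c=(a^2-1)^{-1/2}$. It satisfies $\alpha'(\tau)>0$, and $a$ is the unique root in $(1,\sqrt{E_1})$ of
\[
H(a,E_1,E_2)=0 .
\]
Every admissible $\Psi$ has the form $\Phi C$ with $C$ a multiple of a unitary matrix, so $[\xi]$ is the map $w$ up to a rotation. On $y=\tau$ the latitude $\theta$ of $w$ is given by
\begin{equation}\label{height}
\sin\theta=\frac{\alpha'(\tau)+(a^2-1)e^\rho}{\Lambda a}>0 .
\end{equation}
\end{Proposition}

\begin{proof}
For $|y|<\tau_\infty$ consider
\[
G=\mat{\alpha e^{-\rho}}{-1}{-1}{\alpha e^\rho}.
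\]
Using \eqref{fol}, one checks that $G_x=UG+GU^*$ and that
\[
WG=\mat{1-\alpha^2-\alpha'e^{-\rho}}{\alpha Be^{-i\vartheta}-\alpha\cosh\rho+i\rho_x}{\alpha Be^{i\vartheta}-\alpha\cosh\rho-i\rho_x}{1-\alpha^2-\alpha'e^{\rho}} .
\]
By the first identity, the Hermitian matrix $\Gamma=\Phi^{-1}G(\Phi^*)^{-1}$ depends only on $y$. By the second, $WG$ is Hermitian, so $\Gamma$ commutes with $\sigma_3$. Thus $\Gamma=\operatorname{diag}(g_+,g_-)$ with real functions $g_\pm(y)$, and $g_+g_-|\det\Phi|^2=\alpha^2-1$. The upper left entries of $G$ and $WG$ give
\begin{equation}\label{gpm}
2\Lambda\,g_\pm|\psi_1^\pm|^2=\Lambda\alpha e^{-\rho}\mp(\alpha'e^{-\rho}+\alpha^2-1).
\end{equation}
In particular $g_\pm(-y)=-g_\mp(y)$.

A matrix $\Psi=\Phi C$ is admissible if and only if $CC^*=c\Gamma(\tau)=-c\Gamma(-\tau)$. When $\alpha(\tau)>1$, the matrix $\Gamma(\tau)$ is positive definite. So an admissible $\Psi$ exists if and only if $g_+(\tau)=g_-(\tau)$, and then $C$ is a multiple of a unitary matrix.

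To compute $g_+/g_-$, differentiate $G=\Phi\Gamma\Phi^*$ in $y$, using $\Phi_y=iU\Phi$. The upper left entry yields
\[
g_+'|\psi_1^+|^2+g_-'|\psi_1^-|^2=\alpha'e^{-\rho}-1 .
\]
Where $\alpha^2\ne1$ we insert \eqref{gpm}. The function $e^{-\rho}$ is nonconstant on each horizontal line, since otherwise $\omega'$ would be constant by \eqref{fol}. We may therefore compare the terms free of $e^{-\rho}$, and we find
\[
\Bigl(\log\Bigl|\frac{g_+}{g_-}\Bigr|\Bigr)'=\frac{2\Lambda}{\alpha^2-1}.
\]
Suppose $\alpha(\tau)>1$. Then $\alpha$ takes the value $1$ exactly once in $(0,\tau)$, and at that point $g_+g_-$ has a simple zero. Since $|g_+(0)|=|g_-(0)|$, we conclude that
\begin{equation}\label{pv}
\log\frac{g_+(\tau)}{g_-(\tau)}=2\,\PV\int_0^\tau\frac{\Lambda\,dy}{\alpha^2-1}.
\end{equation}

The set $\{\tau\in(0,\tau_\infty):\alpha(\tau)>1\}$ is an interval with midpoint $\tau_\infty/2$. On it the right-hand side of \eqref{pv} increases strictly from $-\infty$, and for $\tau<\tau_\infty/2$ it equals $2H(\alpha(\tau),E_1,E_2)$. We now use the elementary identity
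\begin{equation}\label{glauert}
\PV\int_0^m\frac{dt}{(t^2-1)\sqrt{m^2-t^2}}=0\qquad(m>1).
\end{equation}
It shows that the value of \eqref{pv} at $\tau_\infty/2$ is
\[
2\Lambda\int_0^{\sqrt{E_1}}\frac{(E_2-t^2)^{-1/2}-(E_2-1)^{-1/2}}{(t^2-1)\sqrt{E_1-t^2}}\,dt>0 .
\]
So \eqref{pv} has exactly one zero. It lies to the left of $\tau_\infty/2$, where $\alpha'>0$. Finally, \eqref{height} follows from \eqref{gpm} with $g_+=g_-$.
\end{proof}

We denote the root in Proposition \ref{closing} by $a(E_1,E_2)$.

\begin{Proposition}\label{monotone}
We have $0<\Theta<2\pi$. For each $j\ge2$, the set
\[
\{(E_1,E_2):\ 1<E_1<E_2,\ \Theta(E_1,E_2)=2\pi/j\}
\]
is a real analytic graph over $E_2\in(j^2,\infty)$. Along it $da/dE_2<0$, and
\begin{align*}
E_1&\to j^2,& a&\to\frac1{\sin\lambda_j}&&\text{as }E_2\downarrow j^2,\\
\sqrt{E_1}&\to\frac1{\sin(\pi/2j)},& a&\to\frac1{\sin(\pi/2j)}&&\text{as }E_2\to\infty .
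\end{align*}
\end{Proposition}

\begin{proof}
Let $r(t)=\Lambda/\sqrt{P(t)}$, with the branch on $\{\Re t\ge0\}\setminus[\sqrt{E_1},\sqrt{E_2}]$ for which $r(1)=1$. The substitution $t^2=Be^{-\omega}$ and \eqref{omega} give
\[
\Theta=4\int_{\sqrt{E_1}}^{\sqrt{E_2}}\frac{\Lambda\,dt}{(t^2-1)\sqrt{-P(t)}} .
\]
We integrate $r(t)/(t^2-1)$ over the boundary of the slit half-plane. The only pole is $t=1$, with residue $\frac12$, and we obtain
\begin{equation}\label{Theta}
\Theta=2\pi-4\int_0^\infty\frac{r(it)\,dt}{1+t^2},\qquad r(it)=\sqrt{\frac{(E_1-1)(E_2-1)}{(E_1+t^2)(E_2+t^2)}} .
\end{equation}
Hence $0<\Theta<2\pi$. Formula \eqref{Theta} extends $\Theta$ analytically to $(1,\infty)^2$. We have $\Theta(E,E)=2\pi/\sqrt E$, and $\Theta\to2\pi$ as $E_1\downarrow1$.

For $n=1,2$,
\[
\frac{\partial r}{\partial E_n}=\frac{(1-t^2)\,r}{2(E_n-1)(E_n-t^2)} .
\]
The factor $1-t^2$ cancels the pole in $H$ and the denominator in \eqref{Theta}. So
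\[
\frac{\partial H}{\partial E_n}=-\frac{X_n}{2(E_n-1)},\qquad\frac{\partial\Theta}{\partial E_n}=-\frac{2Y_n}{E_n-1},
\]
where
\[
X_n=\int_0^a\frac{r(t)\,dt}{E_n-t^2}>0,\qquad Y_n=\int_0^\infty\frac{r(it)\,dt}{E_n+t^2}>0 .
\]
Thus $\Theta$ is strictly decreasing in each variable. It follows that the level set is a real analytic graph over $(j^2,\infty)$, along which $E_1$ decreases from $j^2$. Differentiating $\Theta=2\pi/j$ and $H=0$ along the graph gives
\[
\frac{\partial H}{\partial a}\,\frac{da}{dE_2}=\frac{X_2Y_1-X_1Y_2}{2(E_2-1)Y_1},\qquad\frac{\partial H}{\partial a}>0 .
\]
For $0<t<\sqrt{E_1}$ we have $\frac{E_2-t^2}{E_1-t^2}>\frac{E_2}{E_1}$, and for $t>0$ we have $\frac{E_2+t^2}{E_1+t^2}<\frac{E_2}{E_1}$. Therefore $X_1/X_2>E_2/E_1>Y_1/Y_2$, and $da/dE_2<0$.

For $E_1=E_2=j^2$ we compute $H=\frac1j\artanh\frac aj-\artanh\frac1a$. By \eqref{lambdaj}, its only zero in $(1,j)$ is $a=1/\sin\lambda_j$. The first pair of limits follows from the implicit function theorem.

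As $E_2\to\infty$, let $m$ be the limit of $\sqrt{E_1}$. Dominated convergence in \eqref{Theta} gives
\[
\frac{2\pi}j=2\pi-4\int_0^\infty\frac{\sqrt{m^2-1}\,dt}{(1+t^2)\sqrt{m^2+t^2}}=4\arcsin\frac1m,
\]
so $m=1/\sin\frac\pi{2j}$. For fixed $a'\in(1,m)$,
\[
H(a',E_1,E_2)\to\PV\int_0^{a'}\frac{\sqrt{m^2-1}\,dt}{(t^2-1)\sqrt{m^2-t^2}},
\]
and this limit is negative by \eqref{glauert}. Hence $a'<a<\sqrt{E_1}$ for large $E_2$, and $a\to m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

Fix $j\ge2$. By Proposition \ref{monotone}, $I_j$ is nonempty, and $c=(a^2-1)^{-1/2}$ is a real analytic diffeomorphism from the curve $\{\Theta=2\pi/j\}$ onto $I_j$. For $c\in I_j$ we take the corresponding $E_1,E_2,\omega,w$, the number $\tau$ of Proposition \ref{closing}, and $L=j\ell$.

\begin{proof}[Proof of {\rm(i)}]
Since $a>1/\sin\frac\pi{2j}\ge\sqrt2$ and $\alpha'(\pm\tau)>0$, \eqref{fol} gives on $\partial\Sigma$
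\[
\Re(Be^{-\omega}-1)=e^{-\rho}(\alpha'+a^2\cosh\rho)-1>\tfrac12a^2-1>0 .
\]
By the maximum principle, $\Re(Be^{-\omega}-1)>0$ on $\Sigma$. By \eqref{w}, $w$ has no zeros or poles in $\Sigma$, and the derivative of $-i\log w$ has positive real part. As $\Sigma$ is convex, $\log w$ is injective. Moreover $\log w(z+L)=\log w(z)+2\pi i$. Hence $w$ embeds $\Sigma/L\Z$ in $S^2$.

Along $y=\tau$ the longitude $\Re(-i\log w)$ has positive derivative and increases by $2\pi$ over a period. The latitude lies in $(0,\frac\pi2)$, by \eqref{height} and because $w\neq0$. So this boundary curve is the graph of a function $\phi_{j,c}$, which is real analytic in $(c,s)$. By \eqref{w}, the other boundary curve is its mirror image in the equator, and $\phi_{j,c}$ is even and $\frac{2\pi}j$-periodic. The image of $w$ contains the equator, so it is the closure of $D_{\phi_{j,c}}$.

Since $W$ is $L$-periodic, $\psi^\pm$ are eigenvectors of translation by $L$. The two eigenvalues have product one and quotient $e^{ij\Theta}=1$. So $|\xi|^2$ is $L$-periodic, and by Lemma \ref{transform}(ii), $D_{\phi_{j,c}}$ is a Serrin domain with Neumann constant $c$.

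On $y=\tau$ the pair $(\rho,\vartheta)$ solves $\rho_x=\frac Ba\sin\vartheta$, $\vartheta_x=-a\sinh\rho$, with minimal period $\ell$. Its orbit is the oval
\begin{equation}\label{oval}
B\cos\vartheta-a^2\cosh\rho=\alpha'(\tau),\qquad|\vartheta|<\tfrac\pi2,
\end{equation}
which meets $\{\vartheta=0\}$ in two points. So $\rho(\cdot,\tau)$ has exactly two critical points per period. By symmetry they are $x=0$ and $x=\ell/2$, and the first is the minimum because $\rho(0,\tau)<0$. By \eqref{height}, $\phi_{j,c}$ is strictly increasing on $[0,\frac\pi j]$.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $\Omega$ be a doubly connected Serrin domain with Neumann constant $c$. Take $\tau,L,\omega,\Psi$ from Lemma \ref{transform}(i), and apply Proposition \ref{rigid}.

Suppose first that $\omega\equiv0$. Then $\Psi=\Phi C$, where $\Phi$ has the columns $e^{\pm iz/2}(1,\pm1)^T$. Condition \eqref{gram} becomes
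\[
CC^*=\tfrac c2\operatorname{diag}\bigl((a-\e)e^{\e\tau},\,(a+\e)e^{-\e\tau}\bigr)\qquad\text{for }\e=\pm1 .
\]
So $\tanh\tau=1/a$, and $C$ is a multiple of a unitary matrix. Up to a rotation, $[\xi]$ is the map $w=e^{iz}$, and $\Omega=D_{\arctan c}$.

Otherwise, after a translation in $x$, $\omega$ is one of the functions \eqref{omega}, and $\tau<\tau_\infty$. By Lemma \ref{foliation}, $a=\alpha(\tau)$, so $E_1>1$. By Proposition \ref{closing}, $a=a(E_1,E_2)$, and after a rotation $\ov\Omega=w(\Sigma)$. The period $L$ equals $j\ell$ for some integer $j\ge1$. The map $w$ sends $\R/L\Z$ injectively to the equator, with strictly increasing longitude. Hence $j\Theta=2\pi$. By Proposition \ref{monotone} we get $j\ge2$, $c\in I_j$ and $\Omega=D_{\phi_{j,c}}$.

It remains to see that the listed domains are pairwise noncongruent. Reflection in the equator is an anticonformal involution of $D_\phi$ which exchanges the two boundary components. So the equator is the core circle of the conformal annulus $D_\phi$, and a congruence between two such domains preserves it. Thus the number of strict local maxima of $\phi$ is an invariant. It equals $j$ for $\phi_{j,c}$ and $0$ for a band.
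\end{proof}

The functions on the $j$-th branch of \cite{FMW} have the form $\text{const}+t(\cos js+o(1))$ in $C^2$, as $t\to0$. For small $t\ne0$ they have exactly $j$ maxima. So the corresponding domains belong to our $j$-th family, as stated in the introduction.

\begin{proof}[Proof of {\rm(iii)}]
As $c\downarrow\tan\lambda_j$, we have $E_1,E_2\to j^2$ and $k\to1$. The number $\tau=\int_0^aP^{-1/2}dt$ has a finite limit. So $\omega\to0$ smoothly on $\Sigma$, and \eqref{w} and \eqref{height} show that $\phi_{j,c}\to\lambda_j$ in $C^\infty$.

Now let $c\uparrow\tan\frac\pi{2j}$, and put $m=1/\sin\frac\pi{2j}$. Then $E_2\to\infty$, and $a$ and $\sqrt{E_1}$ tend to $m$. Consequently
\[
\Lambda\sim\sqrt{(m^2-1)E_2},\qquad B\sim m\sqrt{E_2},\qquad\alpha'(\tau)=\sqrt{P(a)}=o(\sqrt{E_2}).
\]
By \eqref{oval}, the extreme values $\pm\rho_0$ of $\rho(\cdot,\tau)$ satisfy $e^{\rho_0}\sim2\sqrt{E_2}/m$. Then \eqref{height} gives
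\[
\min\phi_{j,c}\to0,\qquad\sin(\max\phi_{j,c})\to\frac{2\sqrt{m^2-1}}{m^2}=\sin\frac\pi j .
\]
It also shows that, for each small $\delta>0$, we have $\rho\to\infty$ uniformly on the part of the boundary where $\phi_{j,c}\ge\delta$.

The metric is $b^{-2}e^{2(\rho+u)}|dz|^2$. So the geodesic curvature of $y=\tau$ with respect to the inner normal is
\[
be^{-\rho}(\rho_y+u_y)=\frac{1+c^2}{2c}\,(1-e^{-2\rho})-c .
\]
Where $\phi_{j,c}\ge\delta$, it converges uniformly to $\cot\frac\pi j$. Consider the arc of $\{\phi_{j,c}\ge\delta\}$ over $[0,\frac{2\pi}j]$. At its highest point it is orthogonal to the meridian $s=\frac\pi j$, and the latitude of this point tends to $\frac\pi j$. By continuous dependence for the Frenet equations, the arc converges to the part $\{\theta\ge\delta\}$ of the circle of radius $\frac\pi j$ centered on the equator at $s=\frac\pi j$. Both the domain and the union of the closed discs contain the equator, so letting $\delta\to0$ gives the Hausdorff convergence.
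\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, the set in question is $\bigcup_{j\ge2}I_j$. With $t=\sin\lambda$, equation \eqref{lambdaj} reads $3t^2=1$ for $j=2$, and $3t^4+6t^2=1$ for $j=3$. This gives the last two intervals. For $j\ge4$ and $\lambda=\frac\pi{2j+2}$, the left-hand side of \eqref{lambdaj} exceeds
\[
j\sin\frac\pi{2j+2}\,\tanh\frac{j\pi}{2j+2}\ \ge\ 4\sin\frac\pi{10}\,\tanh\frac{2\pi}5\ >\ 1 .
\]
So $\lambda_j<\frac\pi{2j+2}$, and $I_j$ overlaps $I_{j+1}$. Hence $\bigcup_{j\ge4}I_j=(0,\tan\frac\pi8)=(0,\sqrt2-1)$.
\end{proof}

\begin{Remark}\label{higher}
For $N\ge3$, the tubes and the axially symmetric domains do not exhaust the Serrin domains $D_\phi$, even near the bifurcation points. In \cite[Section 5]{FMW}, axial symmetry serves only to make the kernel of the linearization one-dimensional. The proof applies unchanged to any subgroup of $O(N)$ whose invariant spherical harmonics of degree $j$ form a line.

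Take the product of the symmetry group of an equilateral triangle in the $(x_1,x_2)$-plane with $O(N-2)$. Its invariant harmonics of degree $3$ are the multiples of $Y=\Re(x_1+ix_2)^3$. One obtains Serrin domains $D_{\phi_t}$ with $\phi_t=\text{const}+t(Y+o(1))$. The function $Y$ has exactly three global maxima, so it is not axially symmetric about any axis. By compactness of the set of axes, neither is $\phi_t$ for small $t\ne0$.
\end{Remark}

\section{Appendix}

We prove the fact about entire functions that was used in Proposition \ref{rigid}.

\begin{Lemma}\label{jensen}
Let $\beta\in\{0,\frac12\}$. Let $f\not\equiv0$ be an even or odd entire function with
\[
|f(\mu)|\le C(1+|\mu|)e^{\tau|\Im\mu|}.
\]
Suppose that $f$ vanishes at points $0<\nu_1<\nu_2<\dots$ with $\nu_n\le(n+\beta)\frac\pi\tau+o(1)$. Then $\Pi(\mu)=\prod_n(1-\mu^2/\nu_n^2)$ converges, and $f/\Pi$ is a polynomial of degree at most $2+2\beta$.
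\end{Lemma}

\begin{proof}
The function $f$ has order at most one. By Hadamard's theorem and parity,
\[
f(\mu)=C_0\,\mu^{n_0}\prod(1-\mu^2/\zeta^2),
\]
where the product runs over the pairs $\pm\zeta$ of nonzero zeros. It therefore suffices to show that, counting multiplicities, $f$ has at most $2+2\beta$ zeros besides the $\pm\nu_n$.

Suppose it has $d$ further zeros. The mean of $|\Im\mu|$ over the circle $|\mu|=R$ is $2R/\pi$. So Jensen's formula gives, for large $R$,
\[
d\log R+2\sum_n\log^+\frac R{\nu_n}\le\frac{2\tau R}\pi+\log R+O(1).
\]
Fix $\delta\in(0,\frac12)$. For large $n$ we have $\nu_n\le(n+\beta+\delta)\frac\pi\tau$, so Stirling's formula gives
\[
\sum_n\log^+\frac R{\nu_n}\ge\frac{\tau R}\pi-\Bigl(\beta+\delta+\frac12\Bigr)\log R-O(1).
\]
Letting $R\to\infty$, we get $d\le2+2\beta+2\delta$. As $d$ and $2\beta$ are integers, $d\le2+2\beta$.
\end{proof}

\end{document}
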